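\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
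\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title[Picard rank jumps and Brauer classes]{Counting Picard rank jumps and vanishing Brauer classes on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a K3 surface of geometric Picard rank $\rho\leq 18$ over a number field and a Brauer class on it, we prove that there are $\gg(\log B/\log\log B)^{2/(20-\rho)}$ primes of norm at most $B$ where the Picard rank jumps and the class vanishes geometrically. For $\rho\leq 17$, we show that the self-intersection of the new line bundle can be prescribed, apart from $O(N^\epsilon)$ admissible values up to $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a K3 surface over a number field $K$, let $\rho$ be the Picard rank of $X_{\overline K}$, and fix $\alpha\in\Br(X)$. Both $X$ and $\alpha$ can be reduced modulo all but finitely many primes $\fP$ of $K$. Writing $X_{\overline\fP}$ for the geometric special fiber, we study the set
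\[
\cS(X,\alpha)=\{\fP\mid \rho(X_{\overline\fP})>\rho\ \text{ and $\alpha$ vanishes in }\Br(X_{\overline\fP})\}.
\]
The first condition was considered by Charles \cite{Cha14}, and the second by Frei, Hassett and V\'arilly-Alvarado \cite{FHVA}. For even $\rho$ this set often has density zero. Our main result bounds its size from below, with no hypothesis on $\alpha$, on the discriminant of $X$, or on its bad reduction.

\begin{theorem}\label{main}
Assume that $\rho\leq 18$. Then, as $B\to\infty$,
\[
\bigl|\{\fP\in\cS(X,\alpha)\mid \mathrm N\fP\leq B\}\bigr|\gg\left(\frac{\log B}{\log\log B}\right)^{\frac{2}{20-\rho}}.
\]
\end{theorem}

For odd $\rho$ the set has positive lower density by \cite[Theorem 1.1]{FHVA}, and the case $\rho=20$ follows from complex multiplication, see \S\ref{s:k3proofs}. Hence $\cS(X,\alpha)$ is always infinite.

Our second result prescribes the self-intersection of the new class. Let $T$ be the transcendental lattice of $X$ for some complex embedding, and fix an element of $T$ of self-intersection $-2m_0\neq0$. Call $m\geq1$ \emph{admissible} if $m/m_0\in(\Z_\ell^\times)^2$ for every prime $\ell$ dividing $2\disc T$. The admissible integers form a nonempty union of arithmetic progressions.

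\begin{theorem}\label{main-thin}
Assume that $\rho\leq17$, and let $S$ be a finite set of primes of $K$. Let $E$ be the set of admissible $m$ for which no $X_{\overline\fP}$ with $\fP\notin S$ carries a line bundle of self-intersection $-2m$ orthogonal to $\Pic(X_{\overline K})$. Then $|E\cap[1,N]|\ll_\epsilon N^\epsilon$ for every $\epsilon>0$. Moreover, $E$ contains no infinite increasing sequence $(m_j)$ with $\log m_{j+1}/\log m_j$ bounded.
\end{theorem}

Thus infinitely many jumps occur with $m$ restricted to the values of a polynomial, or to a geometric progression, provided that these values are admissible.

\subsection{Prior work and applications}
Charles \cite{Cha18} proved that two elliptic curves over a number field become isogenous modulo infinitely many primes. After work of Shankar and Tang \cite{ST}, the infinitude of Picard rank jumps on K3 surfaces was established by Shankar, Shankar, Tang and Tayou \cite{SSTT} and, in the presence of bad reduction, by Tayou \cite{Tay}. Maulik and Tayou \cite{MT} treated Brauer classes when $T$ has rank different from $2,4$ and the order of the class is prime to $\disc T$ and to the bad primes. We work with geometric vanishing, which agrees with vanishing over the residue field after a fixed finite extension of $K$, see Remark \ref{r:residue}.

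None of these results is quantitative. David, Fu and Wang \cite{DFW} recently obtained the bound $(\log\log B)^\eta$, for $\eta<1/2$, for the Kummer surface of a product of two non-isogenous elliptic curves. In that case Theorem \ref{main} gives $\log B/\log\log B$. This is still far from the expected order $B^{1/2}/\log B$.

Theorem \ref{main-thin} is a statement about $S$-integrality with respect to special divisors. For ordinary families in characteristic $p$, Jiang and Shankar \cite{JS} proved that the analogue of $E$ is finite. We do not prove finiteness over number fields, where the results of \cite{SSTT,Tay} concern averages over a square class of integers $m$.

The method also counts the split reductions of a generic abelian surface, which are infinite in number by \cite{SSTT,Tay}.

\begin{corollary}\label{cor-split}
Let $Y$ be an abelian surface of geometric Picard rank one over a number field. There is $c>0$ such that $Y$ has geometrically non-simple reduction at $\gg(\log B)^c$ primes of norm at most $B$.
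\end{corollary}

\subsection{Strategy of the proof}
The surface defines a point $x$ of a GSpin Shimura variety of dimension $b=20-\rho$. Following \cite{Cha18,SSTT}, we compare the global intersection number of $x$ with a special divisor $Z(m)$, which has size about $m^{b/2}\log m$, with its local terms. Our treatment differs in three ways.

First, we draw a curve $C$ through $x$ and a CM point $y$. The intersection number of either point with $Z(m)$ is a sum of heights of the points of $C\cap Z(m)$, so the two numbers are comparable. At $y$ it is a count of lattice points at supersingular primes, in the spirit of Gross and Zagier \cite{GZ}, and the factor $\log m$ arises from $\sum\log p/p$. This works for every lattice, and it replaces the integral Borcherds products of \cite{SSTT,Tay,MT}.

Second, we show that near any $p$-adic point all special endomorphisms lie in a single definite lattice. For good reduction this is close to the analysis of Maulik and Poonen \cite{MP}. Our proof enlarges the lattice, as in the embedding trick of Borcherds \cite{Bor98}, and takes place in the generic fiber. It therefore needs no integral model or toroidal compactification at the bad places.

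Third, we use an idea of \cite{SSTT}: the global bound prevents short special endomorphisms from lifting too far. We apply it to all primes at once, summing over a dyadic range of $m$ as is also done in \cite{DFW}. Most of the total for $m\leq N$ then comes from lattices without short vectors. Through such lattices one prime can supply only the share of boundedly many $m$, so $\gg N$ primes are needed.

\subsection{Organization of the paper}
In \S\ref{s:k3} we reduce the results above to a theorem on special divisors. In \S\ref{s:shimura} we set up the heights, state the main estimates, and deduce that theorem from them. The global estimate is proved in \S\ref{s:global}, the local estimates in \S\ref{s:local}, and the estimate over all good places in \S\ref{s:good}.

\section{K3 surfaces and Brauer classes: reduction to special divisors}\label{s:k3}

\subsection{The theorem on special divisors}
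Let $(L,Q)$ be an even lattice of signature $(b,2)$ with $b\geq2$. Let $M$ be its GSpin Shimura variety and $A\to M$ the Kuga--Satake abelian scheme, see \S\ref{s:background}. Let $x$ be a point of $M$ over a number field $F$, with no nonzero special endomorphism over $\overline F$.

For almost all finite places $v$, of norm $q_v$, the special endomorphisms of the geometric reduction of $A_x$ form a positive definite lattice $\Lambda_v$. We say that $x$ \emph{meets $Z(m)$ at $v$} if $Q$ takes the value $m$ on $\Lambda_v$. Fix a nonzero $m_0\in Q(L)$ and a finite set $\Omega$ of primes containing those dividing $2\disc L$. Put
\[
\cN=\{m\geq1\mid m/m_0\in(\Z_\ell^\times)^2\text{ for all }\ell\in\Omega\}.
\]
For $\cN'\subset\cN$, let $\pi(\cN',B)$ be the number of places with $q_v\leq B$ at which $x$ meets $Z(m)$ for some $m\in\cN'$.

\begin{theorem}\label{principal}
\begin{enumerate}
\item If $A_x$ does not have complex multiplication, then $\pi(\cN,B)\gg(\log B/\log\log B)^{2/b}$.
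\item Assume $b\geq3$ and let $S$ be a finite set of places. The set $E$ of $m\in\cN$ such that $x$ meets $Z(m)$ at no place outside $S$ satisfies both conclusions of Theorem \ref{main-thin}.
\item Assume $b\geq3$ and $m_0>0$, and let $\cN'=\{m_0\ell^2\mid \ell\notin\Omega\text{ prime}\}$. Then $\pi(\cN',B)\gg(\log B)^c$ for some $c>0$.
\end{enumerate}
\end{theorem}

\subsection{Proofs of the results on K3 surfaces}\label{s:k3proofs}
Endow $T$ with the form $Q(\lambda)=-\frac12\lambda^2$, of signature $(b,2)$, and let $L\subset T$ have finite index. The period of $X$ defines a point $x\in M(F)$ over a finite extension $F$ of $K$. It has no special endomorphism, since $T$ has no Hodge class. By \cite[Theorem 3 and \S5]{Mad15} and \cite[\S6.6]{HM}, for almost all $v$ there is an embedding
\begin{equation}\label{e:KS}
\Lambda_v\hookrightarrow\Pic(X_{\overline v}),\qquad \lambda^2=-2Q(\lambda).
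\end{equation}
For $\ell$ prime to $v$, the $\ell$-adic classes of its image lie in $L\otimes\Z_\ell\subset H^2(X_{\overline K},\Z_\ell(1))$; see also \cite[\S2.4]{MT}. In particular they are orthogonal to $\Pic(X_{\overline K})$. Passing from places of $F$ to primes of $K$ does not increase norms and loses at most a factor $[F:K]$ in the counts. Taking $L=T$, Theorem \ref{main-thin} follows from Theorem \ref{principal}(2).

\begin{proof}[Proof of Theorem \ref{main}]
Let $r$ be the order of $\alpha$ in $\Br(X_{\overline K})$. Orthogonal projection identifies $H^2(X(\C),\Z)/\Pic(X_{\overline K})$ with $T^\vee$. By the Kummer sequence, $\alpha$ is then given by some $\beta\in T^\vee/rT^\vee$. It vanishes on $X_{\overline v}$ as soon as, for each $\ell\mid r$, the $\ell$-part of $\beta$ comes from $\Pic(X_{\overline v})\otimes\Z_\ell$. This last group is saturated in $H^2(X_{\overline v},\Z_\ell(1))$.

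Suppose that $X$ has complex multiplication. By \cite[Theorem 1.1]{Ito}, we have $\rho(X_{\overline v})=22$ whenever the prime below $v$ in the maximal real subfield of the CM field is inert in that field. Then $\alpha$ vanishes. Such places lie above a set of rational primes of positive density, which gives a lower bound by a power of $B$.

Otherwise, choose a lift $\xi\in T^\vee$ of $\beta$ with $Q(\xi)\neq0$. Put $d=|T^\vee/T|$ and $m_0=Q(d\xi)$, and let
\[
L=d(\Z\xi+r^aT^\vee)\subset T,
\]
where $a>\ord_\ell m_0$ for all $\ell\mid r$. Include the prime divisors of $r$ in $\Omega$. Let $\lambda\in\Lambda_v$ satisfy $Q(\lambda)\in\cN$, and let $\ell\mid r$. Writing $\lambda=d(c\xi+r^aw)$ in $L\otimes\Z_\ell$, we get $Q(\lambda)\equiv c^2m_0\pmod{r^a}$, so $c$ is a unit. Choose $u\in H^2(X_{\overline K},\Z_\ell(1))$ projecting to $\lambda/d$. Then $du-\lambda\in\Pic(X_{\overline K})\otimes\Z_\ell$, so $u\in\Pic(X_{\overline v})\otimes\Z_\ell$ by saturation. As $u$ maps to $c\beta$, the class $\alpha$ vanishes. The rank jumps because $\lambda$ is nonzero and orthogonal to $\Pic(X_{\overline K})$. Now apply Theorem \ref{principal}(1).
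\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-split}]
Let $X$ be the Kummer surface of $Y$, so that $b=3$, and let $h$ be a class on $X$ induced by a polarization of $Y$. The space $T_\Q$ is indefinite of rank $5$, so $T$ represents $m_0=n^2h^2/2$ for some $n\geq1$. If $x$ meets $Z(m_0\ell^2)$ at a good odd place $v$, through a vector $\lambda$, then $\lambda+n\ell h$ is a nonzero isotropic class on $X_{\overline v}$ orthogonal to the sixteen exceptional curves. It gives a numerically nontrivial line bundle of self-intersection zero on $Y_{\overline v}$, which is therefore not simple. Apply Theorem \ref{principal}(3).
\end{proof}

\begin{remark}\label{r:residue}
Suppose that the Galois group of $K$ acts trivially on $H^2(X_{\overline K},\mu_3)$, and let $\fP\nmid3$. Frobenius acts on $\Pic(X_{\overline\fP})$ with finite order and trivially modulo $3$, hence trivially. By the Hochschild--Serre spectral sequence, $\Br(X_\fP)\to\Br(X_{\overline\fP})$ is then injective.
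\end{remark}

\section{GSpin Shimura varieties: special divisors and heights}\label{s:shimura}

\subsection{Background results}\label{s:background}
Write $(u,w)=Q(u+w)-Q(u)-Q(w)$, and let $\Cl(L)$ be the Clifford algebra. Let $M$ be the Shimura variety of $\mathrm{GSpin}(L_\Q)$ whose level consists of the elements of $1+3\Cl(L\otimes\widehat\Z)$. It is smooth and quasi-projective of dimension $b$ over $\Q$. The homology of $A$ is modelled on $\Cl(L)$, on which $L$ acts by left multiplication. We use the following facts from \cite[\S\S3--5]{Mad16} and \cite[\S6]{HM}.

\begin{enumerate}
\item[(a)] The variety $M$ has a smooth model $\cM$ over $\Z[1/6\disc L]$, to which $A$ extends. The lattice $L$ defines saturated quadratic subsheaves $\V_\ell,\V_\dR,\V_\crys$ in the endomorphisms of the realizations of $A$. The fibers of $\V_\ell$ are isometric to $L\otimes\Z_\ell$. The bundle $\V_\dR$ is self-dual, with an integrable connection $\nabla$ and a filtration in which $F^1$ is an isotropic line and $F^0=(F^1)^\perp$. At a point over $W=W(\overline\F_p)$ we have $\V_\crys=\V_\dR$. Frobenius is a semilinear isometry $\varphi$ of $\V_\crys[1/p]$, with $\varphi(F^1)\subset p\V_\crys$ and $\varphi(\V_\crys)\subset p^{-1}\V_\crys$.
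\item[(b)] Over a connected base $Y$, the endomorphisms of $A_Y$ whose realizations lie in these sheaves are called \emph{special}. They form a lattice $V(A_Y)$ of rank at most $b+2$, positive definite for $Q(\lambda)=\lambda\circ\lambda$. The realization maps are isometric, and the de Rham realization is horizontal and lies in $F^0$. For a point $P$, we always take $V(A_P)$ over an algebraically closed field. Over $\C$ it is the lattice of Hodge classes in the Betti fiber.
\item[(c)] The special endomorphisms with $Q(\lambda)=m$ are represented by a finite unramified scheme $Z(m)\to\cM$, whose generic fiber is smooth of dimension $b-1$. In the completion of $\cM$ at an $\overline\F_p$-point, the deformation locus of a nonzero special endomorphism is defined by one equation.
\item[(d)] On $M$, the Kodaira--Spencer map $T_M\to\mathrm{Hom}(F^1,F^0/F^1)$ is an isomorphism.
\end{enumerate}

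On a small complex or $p$-adic polydisc $U\subset M$, the connection trivializes $\V_\dR$. Let $\omega$ be a generator of $F^1$. By (d), the map $P\mapsto[\omega(P)]$ identifies $U$ with an open subset of the quadric $Q=0$. We view special endomorphisms at points of $U$ as vectors in one fixed fiber of $\V_\dR$.

\subsection{Special endomorphisms near a $p$-adic point}
We work over $\C_p$, with closed polydiscs.

\begin{lemma}\label{l:branches}
For each $m$, only finitely many vectors with $Q(\lambda)=m$ are special at some point of $U$. If $\lambda\neq0$ is special at $P$, it is special along the connected component of $P$ in the hypersurface $(\lambda,\omega)=0$, and this component is a branch of $Z(Q(\lambda))$.
\end{lemma}

\begin{proof}
The space $Z(m)\times_MU$ is finite over $U$, so it has finitely many connected components. On each of them the universal special endomorphism is horizontal, hence equal to a constant vector $\lambda$. The image of the component is a closed analytic subset of dimension $b-1$ in $(\lambda,\omega)=0$. That hypersurface is smooth because $Q(\lambda)\neq0$, so the image is one of its connected components.
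\end{proof}

\begin{proposition}\label{p:lattice}
Let $P_0\in M(\C_p)$. There are a polydisc $U$ around $P_0$ and a finitely generated subgroup $\Lambda\subset\V_{\dR,P_0}$, on which $Q$ is $\Z$-valued and positive definite, such that for all $P\in U$,
\[
\Lambda\cap\omega(P)^\perp\subset V(A_P)\subset\Lambda^\vee.
\]
Here $\Lambda^\vee$ is the dual lattice of $\Lambda$ in $\Lambda\otimes\Q$.
\end{proposition}

\begin{proof}
Let $I=\Z u_1\oplus\Z u_2$ with $u_1\perp u_2$ and $Q(u_i)=1$. Let $\widetilde M$ be the Shimura variety of $L\oplus I$. Along the natural map $M\to\widetilde M$, the de Rham bundle becomes $\V_\dR\oplus(I\otimes\mathcal O)$, and the special endomorphisms at $P$ become $V(A_P)\oplus I$.

Put $e=\omega(P_0)$ and choose an isotropic $e'\in\V_{\dR,P_0}$ with $(e,e')=1$. Near $e$, the quadric of $\widetilde M$ is parametrized by
\[
\omega(z)=e+z-Q(z)e',\qquad z\in\langle e,e'\rangle^\perp.
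\]
As coordinates we use those of the component of $z$ in $\V_{\dR,P_0}$, together with $t_i=(u_i,z)$. For a small $\theta\in|\C_p^\times|$, the polydisc $\widetilde U$ of radius $\theta$ is a neighborhood of $P_0$ in $\widetilde M$. Its subset $U=\{t_1=t_2=0\}$ is a neighborhood of $P_0$ in $M$.

Call $\lambda\in\V_{\dR,P_0}$ \emph{small} if $\sup_{\widetilde U}|(\lambda,\omega)|<\theta$. The small vectors form a group, and every vector has a small multiple by a power of $p$. For $\lambda$ small and $u=a_1u_1+a_2u_2\in I\setminus pI$, consider the hypersurface of $\widetilde U$ orthogonal to $\lambda+u$:
\[
Y(\lambda+u):\quad(\lambda,\omega)+a_1t_1+a_2t_2=0.
\]
By Weierstrass preparation it is a graph over a polydisc, so it is nonempty and connected. By Hensel's lemma, $Y(\lambda+u)$ and $Y(\lambda'+u')$ meet if $u$ and $u'$ are independent modulo $p$.

Let $\Lambda$ be the set of small $\lambda$ such that $\lambda+u$ is special along $Y(\lambda+u)$ for every $u\in I\setminus pI$. By Lemma \ref{l:branches}, this can be tested at one point of each $Y(\lambda+u)$. Hence, for $P\in U$, every small vector of $V(A_P)$ lies in $\Lambda$, and $\Lambda\cap\omega(P)^\perp\subset V(A_P)$.

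The set $\Lambda$ contains $0$ and is stable under $\lambda\mapsto-\lambda$. Let $\lambda,\lambda'\in\Lambda$ and $u\in I\setminus pI$. Write $u=u'+u''$ with $u',u''$ independent modulo $p$. At a point of $Y(\lambda+u')\cap Y(\lambda'+u'')$ the sum $\lambda+\lambda'+u$ is special. So $\Lambda$ is a group.

For $\lambda\in\Lambda$ and $n\in\Z$, the vector $n\lambda+u_1$ is special somewhere, so $n^2Q(\lambda)+1$ is a positive integer. Thus $Q(\lambda)\in\Z_{\geq0}$. If $Q(\lambda)=0$, all these vectors have $Q=1$, and Lemma \ref{l:branches} forces $\lambda=0$. Vectors of $\Lambda$ that are independent over $\Z$ therefore have nonzero Gram determinant, so the rank of $\Lambda$ is at most $b+2$. Being contained in the dual of any finitely generated subgroup of full rank, $\Lambda$ is finitely generated.

Finally, let $\lambda\in V(A_P)$, where $P\in U$ has coordinate $z_0$. We know that $\lambda\in\Lambda\otimes\Q$. Choose an isotropic $\iota\in I\otimes\C_p$ with $(u_1,\iota)=1$, so that $(u_2,\iota)^2=-1$. On the disc $z_0+t\iota$, $|t|\leq\theta$, we have $\omega=\omega(z_0)+t\iota$. Hence $\lambda$ is special along this disc by Lemma \ref{l:branches}. For $\lambda'\in\Lambda$, the point $t=-(\lambda',\omega(z_0))$ lies on $Y(\lambda'+u_1)$. Both $\lambda$ and $\lambda'+u_1$ are special there, so $(\lambda,\lambda')\in\Z$.
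\end{proof}

\subsection{An auxiliary curve}\label{s:curve}
In the geometric component of $x$, choose a point $y$ whose period line lies in $\Pi_\C$ for a negative definite plane $\Pi\subset L_\Q$. This is a CM point, and $L_0=V(A_y)$ has rank $b$. Choose a smooth irreducible curve $C\subset M_{\overline\Q}$ through $x$ and $y$, with a local parameter $z$ at each of them, such that:
\begin{enumerate}
\item[(C1)] For every nonzero $\lambda\in\V_{\dR,x}$, extended horizontally, the power series $(\lambda,\omega)$ on $C$ at $x$ is nonzero.
\item[(C2)] The linear form $\psi(\lambda)=(\lambda,\nabla_{d/dz}\omega)(y)$ is nonzero on $L_0\setminus\{0\}$.
\item[(C3)] The curve $C$ is projective, unless $b=2$ and $L_\Q$ is split.
\end{enumerate}
By (d), condition (C1) holds for a suitable finite jet at $x$, because the quadric lies in no hyperplane. Similarly (C2) holds for a suitable tangent vector at $y$, because $F^0/F^1=L_0\otimes\overline\Q$ there. Take for $C$ a general complete intersection of large degree in the Baily--Borel compactification, containing these two jets \cite{AK}. Outside the case excluded in (C3), the boundary has codimension at least $2$ and $C$ misses it.

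We may enlarge $F$. So we assume that $F$ is Galois over $\Q$ and that all these objects are defined over it. Since $x\notin Z(m)$, the pullback of $Z(m)$ is an effective divisor $D_m$ on $C$. Put $\gamma(m)=\sum_{d\mid m}1/d$ if $b=2$, and $\gamma(m)=1$ if $b\geq3$. This function has bounded average and is $O(\log\log 3m)$.

\begin{lemma}\label{l:degree}
We have $\deg D_m\ll\gamma(m)m^{b/2}$.
\end{lemma}

\begin{proof}
If $C$ is projective, the $\deg D_m$ are the Fourier coefficients of a holomorphic modular form of weight $1+b/2$ for a congruence subgroup, by the theorem of Borcherds \cite{Bor99}; see \cite[Theorem B]{HM}. Apply the usual bounds for Eisenstein series and cusp forms. In the split case, $L$ is a lattice of $2\times2$ matrices and $Q$ is a multiple of the determinant. The component of $M$ is covered by a product of two modular curves. On it, $Z(m)$ is a sum of Hecke correspondences of total bidegree $O(\sum_{d\mid m}d)$, which gives the bound.
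\end{proof}

\subsection{Heights}
Let $S$ be the set of places of $F$ above $\infty$ and a large finite set of primes. This set contains $\Omega$, the primes ramified in $F$, and those dividing $6m_0\disc L\disc L_0$. Outside $S$, we require that the compactification $\overline C$ has a smooth proper model with \'etale boundary, and that $C\to M$ extends. We also require that $z$ remains a local parameter and $\omega$ a generator of $F^1$ along $x$ and $y$.

Let $s\in\{x,y\}$ and put $e=\omega(s)$. For $v\notin S$ above $p$ and $t\geq1$, let $\Lambda_{v,t}(s)$ be the lattice of special endomorphisms of $A_s$ over $W/p^t$. These lattices decrease with $t$, and we put $\Lambda_v(s)=\Lambda_{v,1}(s)$. For $\lambda\in\Lambda_{v,t}(s)$, the crystalline realization reduces modulo $p^t$ to the de Rham one, which lies in $F^0$. Hence
\begin{equation}\label{e:congruence}
(\lambda,e)\equiv0\pmod{p^t}.
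\end{equation}
If $\Lambda_{v,t}(s)$ has rank $b+2$, then
\begin{equation}\label{e:fullrank}
p^{2t}\mid\disc\Lambda_{v,t}(s),\qquad \Lambda_{v,t}(s)\otimes\Z_\ell\simeq L\otimes\Z_\ell\quad(\ell\neq p).
\end{equation}
The first assertion follows from \eqref{e:congruence} and the self-duality of $\V_\crys$. The second holds because an endomorphism killing the $\ell$-torsion is divisible by $\ell$.

For nonzero $\lambda\in\Lambda_v(s)$, let $f_\lambda\in W[[z]]$ be the restriction to $C$ of the equation in (c). Then $\lambda\in\Lambda_{v,t}(s)$ if and only if $p^t\mid f_\lambda(0)$.

\begin{lemma}\label{l:vertical}
After enlarging $S$, no $f_\lambda$ is divisible by $p$.
\end{lemma}

\begin{proof}
Fix $\ell$. For almost all $v$, the geometric monodromy group of $\V_\ell$ on $C_{\overline v}$ is conjugate to that on $C_{\overline F}$ \cite[Theorem 8.18.2]{Katz}. If $p\mid f_\lambda$, the finite scheme $Z(Q(\lambda))$ surjects onto $C_{\overline v}$. An open subgroup of the monodromy group then fixes a nonzero vector. So a finite index subgroup of $\pi_1(C(\C))$ has nonzero invariants in the rational Betti fiber. By the theorem of the fixed part \cite{Sch}, they form a constant sub-Hodge structure. It contains $F^1$, since there is no Hodge class at $x$. Then $F^1$ is constant along $C$, contradicting (d).
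\end{proof}

We normalize $|\cdot|_v$ to extend the usual absolute value of $\Q_v$. For $v\notin S$, let $\Delta_v$ be the residue disc $|z|_v<\theta_v=1$ of $s$ in $C$. For $v\in S$, let $\Delta_v$ be a small disc $|z|_v\leq\theta_v$ around $s$ on which $\V_\dR$ is trivialized. For finite $v\in S$, we take it inside the polydisc of Proposition \ref{p:lattice}. Define
\[
H_v^s(m)=[F_v:\Q_v]\sum_{P\in\Delta_v\setminus\{s\}}\mult_P(D_m)\log\frac{\theta_v}{|z(P)|_v},
\]
and put $H^s(m)=\sum_vH^s_v(m)$. All these terms are nonnegative.

The functions $\log(\theta_v/|z|_v)$, extended by zero, are local heights for the divisor $(s)$ on $\overline C$. Thus $H^s(m)=\sum_{P\neq s}\mult_P(D_m)h_s(P)$ for a Weil height $h_s$ attached to $(s)$. Since $(x)$ and $(y)$ have the same positive degree, $h_x\leq2h_y+O(1)$ and $h_y\leq2h_x+O(1)$; see \cite[\S\S B.3, B.8]{HS}. Therefore
\begin{equation}\label{e:transfer}
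\begin{aligned}
H^x(m)&\leq2H^y(m)+O(\deg D_m),\\
H^y(m)&\leq2H^x(m)+O(\deg D_m).
\end{aligned}
\end{equation}

For $v\notin S$, the divisor $D_m$ is cut out on $\Delta_v$ by the product of the $f_\lambda$ with $Q(\lambda)=m$. Lemma \ref{l:vertical} and Weierstrass preparation give
\begin{equation}\label{e:leading}
H^s_v(m)=\log q_v\sum_{\lambda\in\Lambda_v(s),\ Q(\lambda)=m}\ord_p(\text{leading coefficient of }f_\lambda),
\end{equation}
where the leading coefficient is the first nonzero one. We have $f_\lambda(0)=0$ exactly when $\lambda$ lifts to $V(A_s)$. From now on we drop $s$ from the notation when $s=x$. Writing $r(\Lambda,m)$ for the number of vectors of $\Lambda$ with $Q(\lambda)=m$, we obtain
\begin{equation}\label{e:good}
H_v(m)=\log q_v\sum_{t\geq1}r(\Lambda_{v,t},m)\qquad(v\notin S).
\end{equation}

\subsection{Main estimates}
Implied constants may depend on all the data fixed so far, and on $\epsilon$ where it appears in an exponent. The first estimate is global.

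\begin{proposition}\label{p:global}
We have $H(m)\ll m^{b/2+\epsilon}$ and $\sum_{m\leq N}H(m)\ll N^{b/2+1}\log N$. For large $m\in\cN$, we have $H(m)\gg\gamma(m)^{-1}m^{b/2}\log m$.
\end{proposition}

The next two estimates concern averages over $m$.

\begin{proposition}\label{p:average}
For $v\in S$, we have $\sum_{m\leq N}H_v(m)\ll N^{b/2+1}$.
\end{proposition}

\begin{proposition}\label{p:short}
Assume that $A_x$ does not have complex multiplication, and let $0<\delta<1$. Then
\[
\sum_{(v,t)}\log q_v\sum_{1\leq m\leq N}r(\Lambda_{v,t},m)\ll\bigl(\delta^{1/2}+o(1)\bigr)N^{b/2+1}\log N.
\]
The sum runs over the pairs with $v\notin S$ for which $\Lambda_{v,t}$ has a nonzero vector with $Q(\lambda)\leq\delta N$. The implied constant is independent of $\delta$.
\end{proposition}

The last estimate concerns individual values of $m$.

\begin{proposition}\label{p:individual}
Assume $b\geq3$ and let $0<\eta\leq1/10$. There are sets of positive integers $E_v$, indexed by the places of $F$, with the following properties.
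\begin{enumerate}
\item $|E_v\cap(N,2N]|\ll_\eta N^{2\eta}$, uniformly in $v$.
\item For $v\in S$ and $a>1$, the set $E_v$ contains only finitely many chains $n_1<\dots<n_{b+3}$ with $n_{j+1}\geq n_j^2$ and $n_{b+3}\leq n_1^a$.
\item For each small $\kappa>0$ there is $\nu>0$ such that the following holds for large $m\in\cN$. Let $S'\supset S$ be a set of at most $m^\nu$ places, with $m\notin E_v$ for all $v\in S'$. Assume that no place of $S'\setminus S$ lies above a prime divisor $p\leq m^\kappa$ of $m$. Then $\sum_{v\in S'}H_v(m)\ll\kappa\,m^{b/2}\log m$, with a constant independent of $\kappa$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{principal}}
(1) Let $\cG$ be the set of $m\in\cN\cap(N/2,N]$ such that
\[
\gamma(m)\leq c_1,\qquad\sum_{v\in S}H_v(m)\leq c_1N^{b/2},\qquad H(m)\leq c_1N^{b/2}\log N.
\]
By Propositions \ref{p:global} and \ref{p:average}, each condition fails for $O(N/c_1)$ integers. As $\cN$ has positive density, $|\cG|\gg N$ for a large constant $c_1$. The lower bound in Proposition \ref{p:global} and \eqref{e:good} give
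\[
\sum_{v\notin S}\sum_{t\geq1}\log q_v\sum_{m\in\cG}r(\Lambda_{v,t},m)\gg N^{b/2+1}\log N.
\]
Fix $\delta$ so small that the pairs $(v,t)$ of Proposition \ref{p:short} contribute at most half of this sum. For each remaining pair, a packing argument shows that $\Lambda_{v,t}$ has $O(1)$ vectors with $Q(\lambda)\leq N$. If it represents some $m\in\cG$, then so does $\Lambda_{v,t'}$ for all $t'\leq t$, and hence
\[
t\log q_v\leq H(m)\leq c_1N^{b/2}\log N.
\]
So the remaining pairs attached to one place contribute $O(N^{b/2}\log N)$. Therefore $\gg N$ places contribute, and all of them satisfy $\log q_v\leq c_1N^{b/2}\log N$. Taking $N\asymp(\log B/\log\log B)^{2/b}$ proves (1).

(2) We may enlarge the given set of places, so we take it to be $S$. For $m\in E$ we have $H(m)=\sum_{v\in S}H_v(m)$. Apply Proposition \ref{p:individual}(3) with $S'=S$ and $\kappa$ small, and compare with Proposition \ref{p:global}. We find that every large $m\in E$ lies in $\bigcup_{v\in S}E_v$. Since $\eta$ is arbitrary, Proposition \ref{p:individual}(1) gives $|E\cap[1,N]|\ll N^\epsilon$.

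Suppose that $E$ contains an infinite increasing sequence with $m_{j+1}\leq m_j^a$. After passing to a subsequence, $m_j^2\leq m_{j+1}\leq m_j^{2a}$. Among any $(b+2)|S|+1$ consecutive large terms, $b+3$ lie in the same $E_v$. This contradicts Proposition \ref{p:individual}(2).

(3) Take $\eta=1/10$, $\kappa$ small, and $\nu\leq1/10$. Let $S'$ be the union of $S$ and the places at which $x$ meets $Z(m)$ for some $m\in\cN'\cap(N,2N]$. Suppose that $|S'|\leq N^\nu$. The sets $E_v$, $v\in S'$, cover $O(N^{3/10})$ integers of $(N,2N]$, whereas $\cN'$ has $\gg N^{1/2}/\log N$ elements there. So Proposition \ref{p:individual}(3) applies to some such $m=m_0\ell^2$. As $H(m)=\sum_{v\in S'}H_v(m)$, this contradicts Proposition \ref{p:global} for large $N$. Hence $|S'|>N^\nu$. Each $v\in S'\setminus S$ satisfies $\log q_v\ll N^{b/2+\epsilon}$ by \eqref{e:good} and Proposition \ref{p:global}, which proves (3).\qed

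\section{Global estimate}\label{s:global}

We prove Proposition \ref{p:global}. By \eqref{e:transfer} and Lemma \ref{l:degree}, it is enough to prove its three bounds for $H^y(m)$.

\subsection{Background on representation numbers}
Let $\Lambda$ be a positive definite even lattice of rank $b+2\geq4$ and discriminant $D$, with local densities $\delta_\ell(\Lambda,m)$. There are constants $c_b,a_b>0$, depending only on $b$, such that
\begin{equation}\label{e:siegel}
r(\Lambda,m)=c_b\frac{m^{b/2}}{\sqrt D}\prod_\ell\delta_\ell(\Lambda,m)+O_b\bigl(D^{a_b}m^{b/2-1/5}\bigr).
\end{equation}
The main term is Siegel's formula for the genus. The error term is a coefficient of a cusp form whose level and Petersson norm are bounded by a power of $D$ \cite[Theorem 1]{Wai}. It is estimated by Hecke's bound for $b\geq3$, and by the bound coming from Kloosterman sums for $b=2$; see \cite[Chapters 5 and 11]{Iwa}.

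Suppose that $p\notin\Omega$, that $\Lambda\otimes\Z_\ell\simeq L\otimes\Z_\ell$ for $\ell\neq p$, and that $m\in\cN$. For $\ell\in\Omega$, the density $\delta_\ell$ is positive and independent of $m$. For the other $\ell\neq p$, the lattice is self-dual and $\delta_\ell\geq1-1/\ell$. Moreover $\delta_\ell=1+O(\ell^{-3/2})$, unless $b=2$ and $\ell\mid m$. Hence
\begin{equation}\label{e:singular}
\prod_{\ell\neq p}\delta_\ell\gg\gamma(m)^{-1},\qquad\text{and}\qquad\prod_{\ell\neq p}\delta_\ell\ll1\quad\text{if }b\geq3.
\end{equation}
We also use the divisor bound for binary forms. It shows that $L_0^\vee$ represents any number in $[0,m]$ at most $O(m^{b/2-1+\epsilon})$ times.

\subsection{Reductions of the CM point}
The orthogonal complement of $L_0$ in $\V_{\dR,y}$ is a plane containing $e$. Let $e'$ be the isotropic vector of this plane with $(e,e')=1$. For $v\notin S$, the vectors $e,e'$ form an integral basis of it. If $\lambda_1$ denotes the projection of a vector $\lambda$ to this plane, then
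\begin{equation}\label{e:product}
Q(\lambda_1)=(\lambda,e)(\lambda,e').
\end{equation}
Let $w\in\Cl(L_\Q)$ be the product of two orthogonal basis vectors of $\Pi$. The field $\mathbf k=\Q(w)$ is imaginary quadratic.

\begin{lemma}\label{l:CM}
Let $v\notin S$ lie above a prime $p$ inert in $\mathbf k$. Then $\Lambda_v(y)$ has rank $b+2$ and discriminant $p^2|\disc L|$.
\end{lemma}

\begin{proof}
The complex structure on the homology $\Cl(L_\R)$ of $A_y$ is left multiplication by an element of $\R[w]$. So $A_y$ is isogenous to a power of an elliptic curve with complex multiplication by $\mathbf k$, and its reduction $\overline A$ is supersingular.

Inside $\End(\Cl(L_\Q))$, the plane $\Pi$ consists of the odd operators that commute with right multiplication and anticommute with $w$ and with $\Pi^\perp$. This is checked on the monomials in an orthogonal basis. All the operators occurring in these conditions, including the grading, come from quasi-endomorphisms of $A_y$. Since $\End(\overline A)\otimes\Q_\ell$ is the full endomorphism algebra of the rational Tate module, the same conditions define a plane in $\End(\overline A)\otimes\Q$. Its realizations lie in those of $\Pi$, so it consists of special quasi-endomorphisms. Together with $L_0$, this gives rank $b+2$.

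By \eqref{e:fullrank} it remains to compute at $p$. As $\End(\overline A)\otimes\Z_p$ is the endomorphism ring of the Dieudonn\'e module, $\Lambda_v(y)\otimes\Z_p=\V_\crys^{\varphi=1}$. The map $\varphi$ fixes $L_0$, so it permutes the isotropic lines spanned by $e$ and $e'$. It has nonzero fixed vectors in their span, while $\varphi(e)\in p\V_\crys$, so it exchanges the two lines. Thus $\varphi(e)=ue'$ and $\varphi(e')=u^{-1}e$, and (a) forces $\ord_pu=1$. The fixed vectors in this plane are the $ae+\sigma(a)ue'$, where $\sigma$ is the Frobenius of $W$ and $a$ runs through a $\Z_{p^2}$-line generated by a unit. On them $Q$ is $p$ times a self-dual form.
\end{proof}

\subsection{Upper bounds}
We estimate three kinds of contributions to $H^y(m)$.

\emph{Places in $S$.} At most $\deg D_m$ vectors with $Q(\lambda)=m$ are special at some point of $\Delta_v$. They lie in a fixed lattice containing $L_0$, namely the Betti lattice or the lattice $\Lambda^\vee$ of Proposition \ref{p:lattice}. Their coordinates in a fixed basis are $O(\sqrt m)$. By Jensen's formula, each contributes $O(\log2m+|\log|c|_v|)$, where $c$ is the leading coefficient of $(\lambda,\omega)$ at $y$.

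If $\lambda_1=0$, then $c=\psi(\lambda)$ is a nonzero element of $F$ of height $O(\log2m)$. Otherwise $Q(\lambda_1)$ is a nonzero rational number of height $O(\log2m)$, because $Q$ is definite on the complement of $L_0$ in the fixed lattice. In that case $c=(\lambda,e)$, and we use \eqref{e:product}. In both cases $|\log|c|_v|\ll\log2m$. So these places contribute $O(\deg D_m\cdot\log2m)$.

\emph{Places outside $S$, vectors in $L_0$.} Here $f_\lambda(0)=0$. If $p^t\mid f'_\lambda(0)$, then $\lambda$ lifts to $(W/p^t)[z]/(z^2)$. Its de Rham realization there is horizontal and orthogonal to $\omega$, so $p^t\mid\psi(\lambda)$. By \eqref{e:leading} and the product formula for $\psi(\lambda)\neq0$, the vector $\lambda$ contributes $O(\log2m)$ over all $v\notin S$. The total is $O(m^{b/2-1+\epsilon})$.

\emph{Places outside $S$, other vectors.} These contribute
\[
\sum_{v\notin S}\sum_{t\geq1}\log q_v\cdot\bigl|\{\lambda\in\Lambda_{v,t}(y)\setminus L_0\mid Q(\lambda)=m\}\bigr|.
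\]
The lattice $L_0$ is saturated in $\Lambda_v(y)$: use the $\ell$-adic realization for $\ell\neq p$, and the self-duality of $L_0$ at $p$. So $\lambda_1\neq0$ and $\lambda-\lambda_1\in L_0^\vee$. The positive rational number $Q(\lambda_1)$ has bounded denominator prime to $p$. It is divisible by $p^t$, by \eqref{e:congruence} and \eqref{e:product}. The projection of $\Lambda_{v,t}(y)$ is therefore a lattice of rank at most $2$ with minimum $\gg p^t$. It has $O(N/p^t)$ nonzero vectors with $Q\leq N$, and none unless $p^t\ll N$.

It follows that the pair $(v,t)$ gives $O(m^{b/2+\epsilon}/p^t)$ vectors for one $m$, and $O(N^{b/2+1}/p^t)$ vectors for all $m\leq N$ together. Since $\sum_{p^t\ll N}\log p/p^t\ll\log N$, both upper bounds of Proposition \ref{p:global} follow.

\subsection{Lower bound}
Let $m\in\cN$ be large and let $\eta_0>0$ be a small constant. Consider the primes $p\leq m^{\eta_0}$ that are inert in $\mathbf k$, do not divide $m$, and do not lie below $S$. For each of them choose $v\mid p$. By \eqref{e:leading},
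\[
H_v^y(m)\geq\bigl(r(\Lambda_v(y),m)-r(L_0,m)\bigr)\log p.
\]
The lattice $\Lambda_v(y)\otimes\Z_p$ has the self-dual summand $L_0\otimes\Z_p$ of rank at least $2$, so $\delta_p\geq1-1/p$. By Lemma \ref{l:CM}, \eqref{e:siegel} and \eqref{e:singular}, the difference above is $\gg m^{b/2}/(p\gamma(m))$ if $\eta_0$ is small enough. The sum of $\log p/p$ over the inert primes up to $m^{\eta_0}$ is $\gg\log m$, and the divisors of $m$ contribute $O(\log\log m)$ to it. Hence $H^y(m)\gg\gamma(m)^{-1}m^{b/2}\log m$. This proves Proposition \ref{p:global}.\qed

\section{Local estimates}\label{s:local}

We prove Propositions \ref{p:average} and \ref{p:individual}, treating archimedean and non-archimedean places together. Throughout this section $e=\omega(x)$.

\subsection{Lattices and depth}
To each place $v$ we attach a Euclidean lattice $(\Lambda_v,|\cdot|)$ and a \emph{depth} $d_v$ on its nonzero vectors.
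\begin{itemize}
\item For $v\notin S$, the lattice $\Lambda_v$ is as before, $|\lambda|^2=Q(\lambda)$, and $d_v(\lambda)=\log q_v\cdot\max\{t\mid\lambda\in\Lambda_{v,t}\}$.
\item For finite $v\in S$, we let $\Lambda_v$ be the lattice $\Lambda^\vee$ of Proposition \ref{p:lattice}, with $|\lambda|^2=Q(\lambda)$ and $d_v(\lambda)=-\log|(\lambda,e)|_v$.
\item For archimedean $v$, we let $\Lambda_v$ be the Betti lattice with its Hodge norm. Thus $|\lambda|^2=Q(\lambda)+c|(\lambda,e)|^2$ for a constant $c>0$. We put $d_v(\lambda)=\log(|\lambda|/|(\lambda,e)|)$.
\end{itemize}
The depths are finite because $V(A_x)=0$. Let $\Lambda_v(m)$ be the set of $\lambda\in\Lambda_v$ with $Q(\lambda)=m$. For $v\in S$ we require in addition that $\lambda$ is special at some point of $\Delta_v$. The elements of $\Lambda_v(m)$ satisfy $|\lambda|\ll\sqrt m$, and $|\Lambda_v(m)|\leq\deg D_m$ for $v\in S$.

\begin{lemma}\label{l:depth}
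For $v\notin S$ we have $H_v(m)=\sum_{\lambda\in\Lambda_v(m)}d_v(\lambda)$, and for $v\in S$ we have $H_v(m)\ll\sum_{\lambda\in\Lambda_v(m)}\max(1,d_v(\lambda))$. Moreover, uniformly in $v$ and in $\lambda\neq0$,
\begin{equation}\label{e:liouville}
d_v(\lambda)\leq O(|\lambda|^{b+\epsilon}).
\end{equation}
\end{lemma}

\begin{proof}
For $v\notin S$, use \eqref{e:good} and Proposition \ref{p:global}. Let $v\in S$, and fix a norm $\|\cdot\|$ on the $v$-adic de Rham fiber. Let $J(\lambda)$ be the sum of $\log(\theta_v/|z|_v)$ over the zeros of $(\lambda,\omega)$ in $\Delta_v$. By (C1) and Jensen's formula,
\[
J(\lambda)=\log\frac{\|\lambda\|}{|(\lambda,e)|_v}+O(1).
\]
Indeed, for finite $v$ the supremum of $|(\lambda,\omega)|_v$ on the disc is a norm in $\lambda$. For archimedean $v$, the mean of $\log|(\lambda,\omega)|$ on the boundary circle is continuous on the unit sphere. On $\Lambda_v\setminus\{0\}$ we have $\|\lambda\|\asymp|\lambda|$ in the archimedean case. In the finite case $|\lambda|^{-1}\ll\|\lambda\|\ll1$, since $|Q(\lambda)|_v\ll\|\lambda\|^2$. This gives the bound for $H_v(m)$.

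In proving \eqref{e:liouville} for finite $v$, we may multiply $\lambda$ by a fixed integer so that it lies in the lattice $\Lambda$ of Proposition \ref{p:lattice}. In both cases $\lambda$ is then special at every zero of $(\lambda,\omega)$ in $\Delta_v$. So either $J(\lambda)=0$, or $1\leq Q(\lambda)\leq|\lambda|^2$ and $J(\lambda)\leq H(Q(\lambda))\ll|\lambda|^{b+\epsilon}$.
\end{proof}

\subsection{Counting deep vectors}
Let $R\geq2$ and $\tau\geq0$. For finite $v$, the vectors of depth at least $\tau$ form, together with $0$, a sublattice of $\Lambda_v$. Let $\cK_v(R,\tau)$ be the set of its nonzero elements with $|\lambda|\leq R$. Let $c_v(\tau)$ be its covolume, taken to be $\infty$ if its rank is less than $b+2$. For archimedean $v$, put $c_v(\tau)=\exp(2\tau)$ and
\[
\cK_v(R,\tau)=\{\lambda\neq0\mid|\lambda|\leq R,\ |(\lambda,e)|\leq R\exp(-\tau)\}.
\]
In all cases, $\cK_v(R,\tau)$ contains every vector with $|\lambda|\leq R$ and $d_v(\lambda)\geq\tau$. There is $c_2>0$ such that, uniformly in $v$,
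\begin{equation}\label{e:covolume}
c_v(\tau)\gg\exp(c_2\tau).
\end{equation}
For $v\notin S$ this is \eqref{e:fullrank}. For finite $v\in S$, note that a multiple $n\lambda$ of a fixed nonzero vector has depth at least $\tau$ only if $|n|_v\ll\exp(-\tau)$.

\begin{lemma}\label{l:count}
There is a constant $c_3$ such that the following bounds hold uniformly in $v$. Write $\cK=\cK_v(R,\tau)$ and $R_\tau=R\,\tau^{-1/(b+\epsilon)}$.
\begin{enumerate}
\item We have $|\cK|\ll R^{b+2}c_v(\tau)^{-1}+R^{b+1}$. If $\tau\geq c_3\log R$, then $|\cK|\ll R_\tau^{b+1}$.
\item Assume $b\geq3$, $m\asymp R^2$ and $c_v(\tau)\geq c_3$. The number of $\lambda\in\cK$ with $Q(\lambda)=m$ is $\ll R^\epsilon(R^bc_v(\tau)^{-1/2}+R^{b-1})$. If $\tau\geq c_3\log R$, it is $\ll R^\epsilon R_\tau^{b-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\cK$ consists of the nonzero points of a lattice in a symmetric convex body. Let $\mu_1\leq\dots\leq\mu_{b+2}$ be the successive minima, taken to be $\infty$ beyond the rank. Then $\mu_1\gg1/R$, and Minkowski's theorem gives $\prod\mu_i\asymp c_v(\tau)R^{-b-2}$. There is a basis $(e_i)$ of the lattice such that $e_i$ lies in the dilate of the body by $O(\mu_i)$, and every $\sum a_ie_i\in\cK$ has $|a_i|\ll1/\mu_i$ \cite[Chapter VIII]{Cas}. Hence $|\cK|\ll\prod\max(1,1/\mu_i)$, which gives the first bound.

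Let $\tau\geq c_3\log R$ with $c_3$ large. Then $\mu_{b+2}>1$ by \eqref{e:covolume}. Every $\lambda\in\cK$ has depth at least $\tau/2$, so $|\lambda|\gg\tau^{1/(b+\epsilon)}$ by \eqref{e:liouville}. Thus either $\cK$ is empty, or $1\leq1/\mu_1\ll R_\tau$. This completes (1).

For (2) we may assume $\mu_2\leq1$, since otherwise there are at most two solutions. We claim that $Q$ is positive definite on the real span of $e_1,e_2$. Only archimedean $v$ needs an argument. The area $|e_1\wedge e_2|$ is $\gg1$, and $\mu_1\mu_2\leq(\prod\mu_i)^{2/(b+2)}$. So any $u$ in the span satisfies
\[
|(u,e)|\ll|u|\,R^2\mu_1\mu_2\exp(-\tau)\ll|u|\exp\Bigl(\frac{4\tau}{b+2}-\tau\Bigr).
\]
As $b\geq3$ and $\tau$ is large, the claim follows.

Now fix the coordinates $a_i$ with $i\geq3$. The equation $Q(\lambda)=m$ becomes a definite binary equation, with rational coefficients of height $R^{O(1)}$. By the divisor bound it has $O(R^\epsilon)$ solutions. The total is thus $\ll R^\epsilon\prod_{i\geq3}\max(1,1/\mu_i)$. If $\mu_{b+2}\leq1$, the product is at most $(\prod\mu_i)^{-b/(b+2)}\ll R^bc_v(\tau)^{-1/2}$. Otherwise it is at most $\mu_1^{1-b}$. Both bounds in (2) follow.
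\end{proof}

\subsection{Proof of Proposition \ref{p:average}}
Take $R\asymp\sqrt N$, large enough that $|\lambda|\leq R$ on $\Lambda_v(m)$ for $m\leq N$. By Lemma \ref{l:depth}, Lemma \ref{l:count}(1) and \eqref{e:covolume},
\begin{align*}
\sum_{m\leq N}H_v(m)&\ll R^{b+2}+\int_0^\infty|\cK_v(R,\tau)|\,d\tau\\
&\ll R^{b+2}+R^{b+1}\log R+R^{b+1}\int_1^\infty\tau^{-\frac{b+1}{b+\epsilon}}\,d\tau.
\end{align*}
This is $O(N^{b/2+1})$ for $\epsilon<1$.\qed

\subsection{Proof of Proposition \ref{p:individual}}
Let $E_v$ be the set of $m$ for which some $\lambda\in\Lambda_v(m)$ has $d_v(\lambda)\geq m^{b/2-\eta}$.

(1) Apply the second bound of Lemma \ref{l:count}(1) with $R\asymp\sqrt N$ and $\tau=N^{b/2-\eta}$. As $\epsilon\to0$, the exponent of $N$ in that bound tends to $\eta(b+1)/b<2\eta$.

(2) Let $\lambda_1,\dots,\lambda_{b+3}$ be the vectors attached to a chain. Since $\Lambda_v$ has rank at most $b+2$, some $\lambda_j$ is a rational combination of $\lambda_{j+1},\dots,\lambda_{b+3}$. By Cramer's rule we may take coefficients of height $n_1^{O(a)}$. As $\lambda\mapsto(\lambda,e)$ is linear,
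\[
d_v(\lambda_j)\geq n_{j+1}^{b/2-\eta}-O(a\log n_1)\geq n_j^{b-2\eta}-O(a\log n_1).
\]
But $d_v(\lambda_j)\ll n_j^{b/2+\epsilon}$ by \eqref{e:liouville}. So $n_1$ is bounded.

(3) Let $n_v(\tau)$ be the number of $\lambda\in\Lambda_v(m)$ of depth at least $\tau$. For $v\in S'$, Lemma \ref{l:depth} bounds $H_v(m)$ by a constant times
\[
\int_0^{m^{b/2-\eta}}n_v(\tau)\,d\tau,
\]
plus $O(\deg D_m)$ if $v\in S$. By Lemma \ref{l:count}(2), the part of the integral where $c_v(\tau)>m^\kappa$ is
\[
\ll m^\epsilon\bigl(m^{b/2-\kappa/2}+m^{(b-1)/2}+m^{b/2-\eta/b}\bigr),
\]
uniformly in $v$. The first two terms come from $\tau\ll\log m$, and the last one from integrating $R_\tau^{b-1}$. For small $\nu$, the sum of these parts over $S'$ is $O(m^{b/2})$.

It remains to treat the range $c_v(\tau)\leq m^\kappa$. For large $m$ it has length $O(\kappa\log m)$ by \eqref{e:covolume}. If $v\in S$, then $n_v(\tau)\leq\deg D_m\ll m^{b/2}$, so these places contribute $O(\kappa m^{b/2}\log m)$.

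For $v\notin S$, the contribution is the sum of $r(\Lambda_{v,t},m)\log q_v$ over the $t$ for which $\Lambda_{v,t}$ has rank $b+2$ and covolume at most $m^\kappa$. The covolume is at least $2^{-(b+2)/2}p^t$ by \eqref{e:fullrank}. The $O(1)$ primes $p$ dividing $m$ with $m^\kappa<p\ll m^\kappa$ can only occur with $t=1$. They are covered by the previous estimate with $\kappa/2$ in place of $\kappa$. For all other primes that occur, $p\nmid m$ by assumption. The solutions of $Q=m$ modulo $p$ are then nonsingular and number at most $2p^{b+1}$, so $\delta_p\leq2$. For small $\kappa$, formulas \eqref{e:siegel} and \eqref{e:singular} give $r(\Lambda_{v,t},m)\ll m^{b/2}p^{-t}$. Summing over $v$ and $t$, we get
\[
\ll m^{b/2}\sum_{p\ll m^\kappa}\frac{\log p}{p}\ll\kappa\,m^{b/2}\log m.
\]
This proves (3).\qed

\section{Estimate over all good places}\label{s:good}

We prove Proposition \ref{p:short}. Let $\mathcal P$ be the set of primes lying below some $v\notin S$ for which $\Lambda_v$ has rank $b+2$.

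\subsection{Primes of maximal rank}
We count rational primes here, so places of higher residue degree cannot be ignored.

\begin{lemma}\label{l:density}
If $A_x$ does not have complex multiplication, then $\mathcal P$ has density zero.
\end{lemma}

\begin{proof}
Fix $\ell$. Let $G$ be the Zariski closure of the image of $\mathrm{Gal}(\overline\Q/\Q)$ in the representation induced from $\V_{\ell,x}\otimes\overline\Q_\ell$. This representation is a sum of $[F:\Q]$ conjugates of $\V_{\ell,x}\otimes\overline\Q_\ell$, which $G$ permutes. By the theorems of Faltings \cite{Fal}, the identity component $G^\circ$ is reductive. Its derived group acts nontrivially on each summand, since otherwise $A_x$ would have complex multiplication.

If $\Lambda_v$ has rank $b+2$, then Frobenius at $v$ acts on $\V_{\ell,x}$ through an automorphism of finite order of $\Lambda_v$. That order is bounded in terms of $b$. So there is a multiple $n$ of $[F:\Q]$ such that, for $p\in\mathcal P$ different from $\ell$, the Frobenius elements at $p$ lie in
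\[
Y=\{g\in G\mid g^n\text{ is the identity on some summand}\}.
\]
This set is closed and stable under conjugation. By the Chebotarev theorem for $\ell$-adic representations \cite[Chapter 5]{Ser}, it suffices to show that $Y$ contains no component of $G$.

Fix a Borel subgroup of $G^\circ$ and a maximal torus in it. Every component of $G$ contains an element $g$ normalizing both. Then $g$ commutes with the cocharacter $\chi$ given by the sum of the positive coroots, and $\chi$ is nontrivial on each summand. Thus $(\chi(u)g)^n=\chi(u)^ng^n$ is nontrivial on each summand for general $u$, so $\chi(u)g\notin Y$.
\end{proof}

\subsection{Proof of Proposition \ref{p:short}}
Consider first the pairs $(v,t)$ for which $\Lambda_{v,t}$ contains $b+2$ independent vectors with $Q(\lambda)\leq N$. By \eqref{e:fullrank}, we have $p\ll N^{b/2+1}$, and the lattice has $O(N^{b/2+1}p^{-t})$ vectors with $Q(\lambda)\leq N$. By Lemma \ref{l:density}, these pairs contribute
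\[
\ll N^{b/2+1}\sum_{p\in\mathcal P,\ p\ll N^{b/2+1}}\frac{\log p}{p}=o(N^{b/2+1}\log N).
\]

For any other pair, the vectors with $Q(\lambda)\leq N$ span a space of dimension at most $b+1$. If the minimum of $Q$ on $\Lambda_{v,t}\setminus\{0\}$ lies in $(\mu/2,\mu]$, there are $O((N/\mu)^{(b+1)/2})$ of them. Each pair with such a minimum contributes at least $\log q_v$ to $H(m)$ for some $m\leq\mu$. By Proposition \ref{p:global}, the sum of $\log q_v$ over these pairs is therefore $O(\mu^{b/2+1}\log2\mu)$. Summing over the powers of two $\mu\leq2\delta N$ gives
\[
\ll N^{(b+1)/2}\log N\sum_\mu\mu^{1/2}\ll\delta^{1/2}N^{b/2+1}\log N.
\]
This proves Proposition \ref{p:short}, and completes the proof of Theorem \ref{principal}.\qed

\end{document}
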